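\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\epsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esslim}{ess\,lim}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Uniqueness and asymptotic stability of large Riemann solutions in isentropic gas dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the classical solution of the Riemann problem for the one-dimensional isentropic Euler equations, with $1<\gamma<3$, is unique among all bounded entropy solutions. Shocks may have any strength, vacuum is allowed, and no bounded variation or trace hypothesis is made. We treat a primitive of the relative entropy as a one-sided viscosity solution of a Hamilton--Jacobi equation. The homogeneity of its half-relaxed limits reduces the stability of a shock to an inequality on one ray $x=st$. To verify this inequality, we show that every bounded entropy solution has strong traces along Lipschitz curves and is continuous in time. As applications, the artificial viscosity approximation converges for arbitrary Riemann data, and every bounded entropy solution whose initial datum has mean values at $\pm\infty$ approaches the corresponding Riemann solution.
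\end{abstract}

\section{Introduction}

This paper concerns bounded solutions $U=(\rho,m)$, $m=\rho u$, of the isentropic Euler equations
\begin{equation}\label{euler}
\begin{cases}
\partial_t\rho+\partial_x(\rho u)=0,\\
\partial_t(\rho u)+\partial_x\big(\rho u^2+P(\rho)\big)=0,
\end{cases}
\qquad\text{in }(0,\infty)\times\R,
\end{equation}
abbreviated as $\partial_tU+\partial_xf(U)=0$. Throughout,
$$
1<\gamma<3,\qquad \theta=\frac{\gamma-1}{2},\qquad \lambda=\frac{1-\theta}{2\theta}>0,\qquad P(\rho)=\frac{\theta^2}{\gamma}\rho^\gamma .
$$
The sound speed is $c=\theta\rho^\theta$, and the Riemann invariants are $z=u-\rho^\theta$ and $w=u+\rho^\theta$. The set $K_M=\{-M\le z\le w\le M\}$ is compact and convex in the $(\rho,m)$-plane, where the vacuum is the single point $(0,0)$. The weak entropy pairs are $\eta_g=\int g\chi\,d\xi$ and $q_g=\int g\sigma\,d\xi$, with
$$
\chi(\xi;U)=\big(\rho^{2\theta}-(\xi-u)^2\big)_+^{\lambda},\qquad
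\sigma(\xi;U)=\big(\theta\xi+(1-\theta)u\big)\chi(\xi;U).
$$
We use the standard class of solutions from \cite{LPT,LPS}.

\begin{definition}\label{def:sol}
An \emph{entropy solution} is a measurable map $U:(0,\infty)\times\R\to K_M$, for some $M$, such that
\begin{equation}\label{entropy}
\partial_t\eta_g(U)+\partial_xq_g(U)\le0
\end{equation}
in distributions for every convex $g\in C^2(\R)$.
\end{definition}

Affine functions $g$ give \eqref{euler}, and $g=\xi^2$ gives the energy inequality. We always take the representative that is weak-$*$ continuous in $t\ge 0$, and call $U(0,\cdot)$ the initial datum.

Entropy solutions exist for all data with values in $K_M$. This was proved by compensated compactness, in the works of DiPerna \cite{D83}, Ding, Chen and Luo \cite{DCL}, and Lions, Perthame and Souganidis \cite{LPS}. The method does not give uniqueness. The first test case is the Riemann datum
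\begin{equation}\label{riemann}
U(0,x)=U_L\quad\text{for }x<0,\qquad U(0,x)=U_R\quad\text{for }x>0 .
\end{equation}
It has a classical self-similar solution $\overline U(x/t)$, made of a 1-wave from $U_L$ to an intermediate state $U_I$ and a 2-wave from $U_I$ to $U_R$. Each wave is a shock or a rarefaction, and $\overline U$ contains no vacuum if it contains a shock. We ask whether $\overline U$ is the only entropy solution with this datum.

\subsection{The Hamilton--Jacobi approach}

In their study of KPP fronts in shifting environments, Lam and Yu \cite{LY} observed that half-relaxed limits \cite{BP} taken over the hyperbolic rescalings are homogeneous of degree one, whether or not the rescalings converge. A uniqueness problem with singular initial data thereby becomes a comparison problem in the variable $s=x/t$. In their setting one viscosity inequality follows from information valid almost everywhere, while the other needs information at every point.

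Our argument for \eqref{euler} can be phrased in similar terms, in the following steps.
\begin{enumerate}
\setlength\itemsep{0em}
\item Let $G(t,x)$ be a weighted relative entropy between $U(t,\cdot)$ and a shock placed at $x$. We want $\min_xG$ to be non-increasing. The equations control $G$ almost everywhere, but the minimum points may form a null set.
\item At any point, the lower half-relaxed limit of the rescalings of $G$ has the form $t\,\omega(x/t)$.
\item Among the lines that can lie below such profiles, choose an extremal one. It is tangent to a parabola solving the reduced equation
\begin{equation}\label{reduced}
\phi-s\phi'-N|\phi'|^2=r .
\end{equation}
\item Comparison with $t\phi(x/t)$ forces the extremal potential to be linear along an entire ray.
\item On this ray the solution has traces, and the Rankine--Hugoniot relations give the required sign.
\end{enumerate}
Up to normalization and sign, \eqref{reduced} is the reduced equation of \cite{LY} in a homogeneous environment, without the obstacle. The traces in the last step require a separate argument.

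\subsection{Uniqueness in the presence of shocks}

Put $\Pi=P/(\gamma-1)$. For $V=(\bar\rho,\bar\rho\bar u)$, the relative entropy and its flux are
\begin{align*}
\eta(U|V)&=\tfrac12\rho(u-\bar u)^2+\Pi(\rho)-\Pi(\bar\rho)-\Pi'(\bar\rho)(\rho-\bar\rho),\\
q(U|V)&=u\,\eta(U|V)+\big(P(\rho)-P(\bar\rho)\big)(u-\bar u).
\end{align*}
When $\overline U$ has no shock, this pair gives uniqueness among bounded entropy solutions \cite{D79,C00}. For shocks, DiPerna \cite{D79} and Chen, Frid and Li \cite{CF,CFL} obtained uniqueness among solutions of locally bounded variation.

Leger and Vasseur \cite{LV} replaced bounded variation by a \emph{strong trace property} along Lipschitz curves. It enters the construction of a curve along which the shock is shifted. The same hypothesis is made in the contraction theory of Serre, Kang and Vasseur \cite{SV,KV}, in Krupa's work on Riemann problems \cite{K}, and in the weak--BV uniqueness theorem of Chen, Krupa and Vasseur \cite{CKV}. Compensated compactness is not known to supply it, and this is a recognized open point of that theory. There are also uniqueness results for small waves within classes of vanishing viscosity limits \cite{BB,KV21}.

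Strong traces exist for nondegenerate scalar laws \cite{V01}. For $\gamma=3$, where the kinetic operator is free transport, Vasseur \cite{V99} proved time continuity and Golding \cite{G} proved the existence of traces. Ancona, Marconi and Talamini \cite{AMT} obtained time continuity and a Liouville theorem for strictly hyperbolic, genuinely nonlinear $2\times2$ systems, a setting which excludes vacuum. To our knowledge, for $1<\gamma<3$ neither traces along curves nor the uniqueness of a single shock was known in the class of Definition \ref{def:sol}.

\subsection{Main results}

\begin{theorem}\label{thm:unique}
For any $U_L,U_R\in K_M$, the only entropy solution with the datum \eqref{riemann} is $\overline U(x/t)$.
\end{theorem}

The next theorem removes the trace hypothesis from the stability results of \cite{LV,KV} for \eqref{euler}. The reflection $(x,u)\mapsto(-x,-u)$ gives its counterpart for 2-shocks.

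\begin{theorem}\label{thm:stable}
Let $V,W\in K_M$ be the left and right states of a 1-shock. There is $A_0=A_0(\gamma,M,V,W)$ with the following property. If $A\ge A_0$, and $U$ is an entropy solution with values in $K_M$ such that $U(0,\cdot)-V\in L^2(-\infty,0)$ and $U(0,\cdot)-W\in L^2(0,\infty)$, then
$$
t\mapsto\min_{x\in\R}\Big[A\int_{-\infty}^x\eta(U(t,y)|V)\,dy+\int_x^\infty\eta(U(t,y)|W)\,dy\Big]
$$
is non-increasing on $[0,\infty)$.
\end{theorem}

Both proofs use the following regularity result.

\begin{theorem}\label{thm:trace}
Every entropy solution $U$ belongs to $C([0,\infty);L^1_{loc}(\R))$. For every Lipschitz function $h:[0,\infty)\to\R$ there are bounded measurable functions $U_\pm(t)$ such that
\begin{equation}\label{trace}
\esslim_{y\downarrow0}\int_0^T\big|U(t,h(t)\pm y)-U_\pm(t)\big|\,dt=0\qquad\text{for all }T>0 .
\end{equation}
\end{theorem}

\begin{remark}
The trace hypothesis of \cite{LV,CKV} has a supremum over $y$ inside the time integral, so it is stronger than \eqref{trace}. The Hamilton--Jacobi argument makes \eqref{trace} sufficient, because no shift has to be constructed.
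\end{remark}

\begin{remark}
We use all the inequalities \eqref{entropy}, as well as boundedness. We make no claim about solutions that satisfy only the energy inequality, about unbounded limits of the Navier--Stokes equations, or about uniqueness for general data.
\end{remark}

\subsection{Applications to large time behavior and vanishing viscosity}

Chen and Frid \cite{CF} showed how compactness and uniqueness for the Riemann problem determine large time behavior. Since Theorem \ref{thm:unique} only requires the datum to be attained weakly, we can allow oscillations that persist at infinity, such as two different almost periodic patterns.

\begin{theorem}\label{thm:large}
Let $U$ be an entropy solution such that
$$
\frac1L\int_{-L}^0U(0,x)\,dx\to U_L,\qquad \frac1L\int_0^LU(0,x)\,dx\to U_R\qquad\text{as }L\to\infty .
$$
Then $\displaystyle\lim_{t\to\infty}\int_{-S}^S|U(t,st)-\overline U(s)|\,ds=0$ for every $S>0$.
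\end{theorem}

\begin{corollary}\label{cor:visc}
Let $U^\ep$ be the approximations of \cite{D83,LPS} for the datum \eqref{riemann}, which solve $\partial_tU^\ep+\partial_xf(U^\ep)=\ep\,\partial_{xx}U^\ep$ with regularized data. The whole family converges to $\overline U(x/t)$ in $L^1_{loc}$ as $\ep\to0$, whatever the size of $U_L-U_R$.
\end{corollary}

\section{Proof of Theorems \ref{thm:unique} and \ref{thm:stable}}\label{sec:2}

\subsection{Outline of the main arguments}

In this section we take Theorem \ref{thm:trace} for granted. Its proof, in Section \ref{sec:3}, uses nothing from this section except the following known result. We fix $M$ so that $K=K_M$ contains all the states under discussion.

\begin{proposition}[\cite{D83,DCL,LPS}]\label{prop:compact}
A sequence of $K$-valued maps satisfying \eqref{entropy} for all convex $g$ on an open set has a subsequence converging in $L^1_{loc}$. The limit satisfies the same inequalities.
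\end{proposition}

The functions $f$, $\eta(\cdot|V)$ and $q(\cdot|V)$ are Lipschitz on $K$. For a constant state $V$,
\begin{equation}\label{rel}
\partial_t\eta(U|V)+\partial_xq(U|V)\le0,\qquad |q(U|V)|\le C\eta(U|V).
\end{equation}
If $V$ is not the vacuum, then $\eta(U|V)$ is comparable to $|U-V|^2$ on $K$. Write
$$
B(U,s|V)=q(U|V)-s\,\eta(U|V).
$$
We call $(U_-,U_+,s)\in K^2\times\R$ \emph{admissible} if
$$
f(U_+)-f(U_-)=s(U_+-U_-),\qquad B(U_+,s|V)\le B(U_-,s|V)\quad\text{for all }V.
$$
The case $U_-=U_+$ is included. Testing \eqref{euler} and \eqref{rel} with functions concentrated near a curve shows that the triple $(U_-(t),U_+(t),h'(t))$ of Theorem \ref{thm:trace} is admissible for a.e.\ $t$.

Now fix a 1-shock with left state $V$ and right state $W$, and set
$$
\tilde\eta=A\eta(\cdot|V)-\eta(\cdot|W),\qquad D(U_-,U_+,s)=B(U_+,s|W)-A\,B(U_-,s|V).
$$
The following algebraic fact comes from \cite{LV,KV}. A proof is given in Appendix \ref{sec:A}.

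\begin{lemma}\label{lem:alg}
There is $A_0>0$ such that, for $A\ge A_0$, every admissible triple with $\tilde\eta(U_-)\le0\le\tilde\eta(U_+)$ satisfies $D(U_-,U_+,s)\le0$.
\end{lemma}

We first turn this statement about jumps into a statement about every point of every entropy solution (Proposition \ref{prop:HJ}). We then apply it at the minimum points of the weighted relative entropy.

\subsection{Reduction to a ray}

Fix $A\ge A_0$. Let $C_0$ bound $\eta(\cdot|V)$, $\eta(\cdot|W)$ and the absolute values of their fluxes on $K$.

\begin{definition}
Let $U$ be a $K$-valued entropy solution. A \emph{potential} of $U$ on a rectangle, possibly unbounded, is a function $G=AG_1+G_2$, where
\begin{equation}\label{P1}
\begin{aligned}
\partial_xG_1&=\eta(U|V),&\qquad \partial_tG_1&\le-q(U|V),\\
\partial_xG_2&=-\eta(U|W),&\qquad \partial_tG_2&\le q(U|W)
\end{aligned}
\end{equation}
in distributions, and where at all points
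\begin{equation}\label{P2}
G_i(t',x')\le G_i(t,x)+C_0\big(t'-t+|x'-x|\big)\qquad\text{if }t'\ge t .
\end{equation}
\end{definition}

For continuous $G_i$, \eqref{P2} follows from \eqref{P1}. At an interior point $(t_0,x_0)$, define
$$
G^\ep(t,x)=\frac{G(t_0+\ep t,x_0+\ep x)-G(t_0,x_0)}{\ep},\qquad
G_*(t,x)=\liminf_{\substack{\ep\to0\\(t',x')\to(t,x)}}G^\ep(t',x').
$$
Since $G^\ep(\kappa t,\kappa x)=\kappa G^{\kappa\ep}(t,x)$ for $\kappa>0$, we have
$$
G_*(t,x)=t\,\omega(x/t)\qquad\text{for }t>0,
$$
with $\omega:\R\to[-\infty,\infty)$. We call $\omega$ the \emph{profile} of $G$ at $(t_0,x_0)$.

\begin{proposition}\label{prop:HJ}
Every profile satisfies $\inf_s\omega(s)\le0$.
\end{proposition}

Let $\Sigma$ be the set of $(a,p)\in\R^2$ for which some $K$-valued entropy solution has a potential on $[0,\infty)\times\R$ with
\begin{equation}\label{Sigma}
G_1(0,0)=G_2(0,0)=0,\qquad G(t,x)\ge at+px\quad\text{for }t>0,\ x\in\R .
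\end{equation}

\begin{lemma}\label{lem:Sigma}
The set $\Sigma$ is closed, and $a,|p|\le(A+1)C_0$ on $\Sigma$. If a profile satisfies $\omega(s)\ge a+ps$ for all $s$, then $(a,p)\in\Sigma$.
\end{lemma}

\begin{proof}
The bounds follow from \eqref{P2}. For each of the other two assertions we have solutions $U^n$ with potentials $G^n$, defined on rectangles exhausting $[0,\infty)\times\R$, such that $G^n_i(0,0)=0$ and $\liminf_nG^n\ge at+px$ for $t>0$. For the last assertion these are the rescalings at $(t_0,x_0)$.

By \eqref{P2}, $G^n_i\le C_0(t+|x|)$. The lower bound on $G^n$ then bounds each $G_i^n$ from below pointwise for $t>0$, and \eqref{P2} makes this locally uniform for $t\ge0$. The functions $G^n_i-C_0t$ are non-increasing in $t$ and equi-Lipschitz in $x$. By Helly's theorem and Proposition \ref{prop:compact}, along a subsequence $G_i^n$ converges everywhere and $U^n$ converges in $L^1_{loc}$. The limit satisfies \eqref{P1}--\eqref{Sigma}.
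\end{proof}

We will repeatedly use an elementary fact. If $\cE(t)-Ct$ is non-increasing for some $C$, then $\cE$ is differentiable a.e.; if moreover $\cE'\le0$ a.e., then $\cE$ is non-increasing.

\begin{lemma}\label{lem:ray}
Let $N>0$, and let $(a,p)$ maximize $a-Np^2$ over $\Sigma$. Then every potential satisfying \eqref{Sigma} obeys
$$
G(t,s_0t)=(a+ps_0)t\quad\text{for all }t>0,\qquad\text{where }s_0=-2Np .
$$
\end{lemma}

\begin{proof}
Let $r=a-Np^2$ and $\phi(s)=r-s^2/(4N)$. Then $\phi$ solves \eqref{reduced}, and
\begin{equation}\label{tangent}
a+ps-\phi(s)=\frac{(s-s_0)^2}{4N}.
\end{equation}
Set $\cE(t)=\min_x[G(t,x)-t\phi(x/t)]$. The minimum is attained because $G$ is Lipschitz in $x$. By \eqref{Sigma} and \eqref{tangent}, $\cE\ge0$. By \eqref{P2}, there is $C$ such that $\cE(t)\le Ct$ and $\cE(t)-Ct$ is non-increasing.

Suppose $\cE$ is differentiable at $t_1>0$, and let $x_1=s_1t_1$ be a minimum point. Then $\cE(t)+t\phi(x/t)$ touches $G$ from below at $(t_1,x_1)$. Applying Lemma \ref{lem:Sigma} to the profile at this point gives
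$$
\big(\cE'(t_1)+\phi(s_1)-s_1\phi'(s_1),\ \phi'(s_1)\big)\in\Sigma .
$$
By \eqref{reduced} and the maximality of $r$, we get $\cE'(t_1)+r\le r$. Hence $\cE\equiv0$. In view of \eqref{Sigma} and \eqref{tangent}, the value zero can be attained only at $x=s_0t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:HJ}]
If the assertion fails, then $(a_0,0)\in\Sigma$ for some $a_0>0$. By Lemma \ref{lem:Sigma}, for each $N$ there is a maximizer $(a_N,p_N)$ as in Lemma \ref{lem:ray}. It satisfies $a_N\ge a_0$ and $Np_N^2\le(A+1)C_0$.

Let $U$ and $G$ be a corresponding solution and potential, and let $U_\pm(t)$ be the traces on the ray $x=s_Nt$, where $s_N=-2Np_N$. Lemma \ref{lem:ray} gives
$$
G(t,s_Nt+y)-G(t,s_Nt)\ge p_Ny\qquad\text{for all }y\in\R .
$$
Since $\partial_xG=\tilde\eta(U)$, dividing by $y$ and using \eqref{trace} yields
\begin{equation}\label{order}
\tilde\eta(U_-)\le p_N\le\tilde\eta(U_+)\qquad\text{for a.e. }t.
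\end{equation}
By \eqref{P1}, for a.e.\ $y>0$ we have, in distributions in $t$,
$$
\frac{d}{dt}\big[AG_1(t,s_Nt-y)+G_2(t,s_Nt+y)\big]\le D\big(U(t,s_Nt-y),U(t,s_Nt+y),s_N\big).
$$
Letting $y\downarrow0$ gives
\begin{equation}\label{growth}
a_N+p_Ns_N\le D(U_-,U_+,s_N)\qquad\text{for a.e. }t.
\end{equation}

Choose a time at which \eqref{order} and \eqref{growth} hold and the triple is admissible. If $U_-\ne U_+$, then $|s_N|$ is at most the Lipschitz constant of $f$ on $K$. If $U_-=U_+$, then $\partial_sD=\tilde\eta(U_-)=p_N$, so \eqref{growth} remains true with $s_N$ replaced by $0$. We thus obtain a bounded sequence of admissible triples. As $p_N\to0$, a limit point satisfies $\tilde\eta(U_-)\le0\le\tilde\eta(U_+)$ and $D\ge a_0$. This contradicts Lemma \ref{lem:alg}.
\end{proof}

\begin{corollary}\label{cor:touch}
Suppose that a potential satisfies $G(t,x)\ge\cE(t)$ near $(t_0,x_0)$, with equality at that point. If $\cE'(t_0)$ exists, then $\cE'(t_0)\le0$.
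\end{corollary}

\begin{proof}
The profile at $(t_0,x_0)$ is bounded below by $\cE'(t_0)$.
\end{proof}

\subsection{Stability and uniqueness}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Let $G_1=\int_{-\infty}^x\eta(U|V)$ and $G_2=\int_x^\infty\eta(U|W)$. Integrating \eqref{rel} over large trapezoids, and using time continuity, shows that these are finite and satisfy \eqref{P1} and \eqref{P2}. The potential $AG_1+G_2$ tends to $+\infty$ as $|x|\to\infty$, so its minimum $\cE(t)$ is attained. By \eqref{P2}, $\cE(t)-(A+1)C_0t$ is non-increasing. By Corollary \ref{cor:touch}, $\cE'\le0$ a.e.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
By Theorem \ref{thm:trace} the datum is attained strongly. Hence \eqref{rel} gives $C_1>M$ such that $U=\overline U=U_L$ for $x<-C_1t/2$, and $U=\overline U=U_R$ for $x>C_1t/2$. Below, the constants $C$ do not depend on $A$. Up to reflection, there are three cases.

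\medskip
\noindent\emph{Case (i): no shock.} This case is known \cite{D79,C00}, and we recall the argument. Define the velocity $\bar u$ of $\overline U$ to be $x/t$ in a vacuum between two fans, and extend it by a constant into an unbounded vacuum. Then $\bar u$ and $\bar\rho^\theta$ are locally Lipschitz for $t>0$, and $\partial_x\bar u\ge0$. The product rule gives
$$
\partial_t\eta(U|\overline U)+\partial_xq(U|\overline U)\le-\partial_x\bar u\,\big[\rho(u-\bar u)^2+P(\rho)-P(\bar\rho)-P'(\bar\rho)(\rho-\bar\rho)\big]\le0 .
$$
Thus $\int\eta(U|\overline U)\,dx$ is non-increasing and at most $Ct$, so it vanishes.

\medskip
\noindent\emph{Case (ii): two shocks, with speeds $s_1<s_2$.} For $x_1\le x_2$, set
$$
\cG(t,x_1,x_2)=A\int_{-\infty}^{x_1}\eta(U|U_L)+\int_{x_1}^{x_2}\eta(U|U_I)+A\int_{x_2}^\infty\eta(U|U_R),
$$
and let $\cE(t)$ be its minimum. It is attained with $|x_1|,|x_2|\le C_1t$, and
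$$
\cE(t)\le\cG(t,-C_1t,C_1t)\le Ct .
$$
Let $Z$ be the step function with values $U_L,U_I,U_R$ and jumps at the minimum points $x_1,x_2$. Conservation gives $\int(U-\overline U)\,dx=0$, that is,
$$
(x_1-s_1t)(U_L-U_I)+(x_2-s_2t)(U_I-U_R)=\int(Z-U)\,dx .
$$
The two jump vectors are nonzero multiples of $(1,s_1)$ and $(1,s_2)$. Therefore
\begin{equation}\label{positions}
|x_1-s_1t|+|x_2-s_2t|\le C\|U(t,\cdot)-Z\|_{L^1}.
\end{equation}
If $x_1=x_2$, the left side is at least $(s_2-s_1)t$, while the right side is at most $C(t\cE(t)/A)^{1/2}\le CtA^{-1/2}$. We fix $A$ so large that this is impossible and that Lemma \ref{lem:alg} applies to both shocks. Then $x_1<x_2$ for all $t>0$.

For each pair of compact intervals $I_1<I_2$ with rational endpoints, choose $x_0$ strictly between them. Put $Q(t)=\int_0^tq(U_+|U_I)\,dt'$, where $U_+$ is the right trace on $x=x_0$. On $I_1\times I_2$ we have $\cG=G^{(1)}(t,x_1)+G^{(2)}(t,x_2)$, with
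\begin{align*}
G^{(1)}(t,x)&=A\int_{-\infty}^x\eta(U|U_L)+\int_x^{x_0}\eta(U|U_I)+Q(t),\\
G^{(2)}(t,x)&=A\int_x^\infty\eta(U|U_R)+\int_{x_0}^x\eta(U|U_I)-Q(t).
\end{align*}
By \eqref{rel}, $G^{(1)}$ is a potential for the first shock on $\{x<x_0\}$. After reflection, $G^{(2)}$ is a potential for the second.

For a.e.\ $t$, the function $\cE$ and the countably many functions $\cE_j=\min_{I_j}G^{(j)}$ are all differentiable. At such a time choose $I_j$ with $x_j$ in its interior. Then $\cE\le\cE_1+\cE_2$, with equality at $t$. Corollary \ref{cor:touch} gives $\cE'(t)=\cE_1'(t)+\cE_2'(t)\le0$. Since $\partial_t\cG$ is bounded above, we conclude that $\cE\equiv0$. Hence $U(t,\cdot)=Z$, and \eqref{positions} gives $x_j=s_jt$.

\medskip
\noindent\emph{Case (iii): a 1-shock and a 2-rarefaction, possibly of zero strength.} We place the rarefaction according to the mass coordinate of $U$. Let $Y$ be the Lipschitz function with $\partial_xY=\rho$, $\partial_tY=-m$ and $Y(0,0)=0$. Parametrize the states of the fan by $\zeta=\hat\rho\hat c$, and call them $\mathcal R(\zeta)=(\hat\rho,\hat\rho\hat u)$. Extend $\mathcal R$ by $U_I$ for $\zeta\le\rho_Ic_I$ and by $U_R$ for $\zeta\ge\rho_Rc_R$. With $\hat P=P(\hat\rho)$ and dots denoting derivatives in $\zeta$, we have $\dot{\hat u}\ge0$ and $\dot{\hat P}=\zeta\dot{\hat u}$.

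Set $\hat U=\mathcal R(\zeta)$ with $\zeta=Y/t$. Then $\partial_x\zeta=\rho/t$ and $\partial_t\zeta=-(m+\zeta)/t$. Moreover,
\begin{align*}
\partial_\zeta\eta(U|\mathcal R)&=\dot{\hat u}\,\big[\zeta(1-\rho/\hat\rho)-\rho(u-\hat u)\big],\\
\partial_\zeta q(U|\mathcal R)&=u\,\partial_\zeta\eta(U|\mathcal R)-\dot{\hat u}\,\big[\zeta(u-\hat u)+P(\rho)-\hat P\big].
\end{align*}
Since $\zeta^2=\hat\rho^2P'(\hat\rho)$ in the fan, the product rule gives
\begin{equation}\label{rare}
\partial_t\eta(U|\hat U)+\partial_xq(U|\hat U)\le-\frac{\dot{\hat u}}{t}\Big[\rho\big(P(\rho)-\hat P\big)-\hat\rho P'(\hat\rho)(\rho-\hat\rho)\Big]\le0 .
\end{equation}
The last inequality holds because $\rho\mapsto\rho(P(\rho)-\hat P)$ is convex. Define
$$
\cG(t,x)=A\int_{-\infty}^x\eta(U|U_L)+\int_x^\infty\eta(U|\hat U),\qquad\cE(t)=\min_x\cG(t,x)\le Ct,
$$
and let $x_1\in[-C_1t,C_1t]$ be a minimum point. By the Cauchy--Schwarz inequality,
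\begin{equation}\label{close}
\int_{-\infty}^{x_1}|U-U_L|\,dx+\sup_{x\le x_1}\big|Y(t,x)-\rho_L(x-u_Lt)\big|\le CtA^{-1/2}.
\end{equation}
For large $A$, it follows that $Y<\rho_Ic_It$, and hence $\hat U=U_I$, whenever $x\le\min\{x_1,u_Lt\}$.

We claim that $x_1\le u_Lt$ if $A$ is large. Otherwise \eqref{close} implies
$$
\frac1t\int_{-C_1t}^\infty\eta(U|\hat U)\,dx\ge(C_1+u_L)\,\eta(U_L|U_I)-CA^{-1/2}.
$$
On the other hand, integrating \eqref{rare} bounds the left side by
$$
C_1\eta(U_L|U_I)+q(U_L|U_I)=(C_1+u_L)\,\eta(U_L|U_I)+(P_L-P_I)(u_L-u_I).
$$
The last product is negative for a 1-shock, which proves the claim.

Thus $\hat U=U_I$ near $(t,x_1)$, and by \eqref{rare} $\cG$ is a potential there. Corollary \ref{cor:touch} gives $\cE\equiv0$ as before. So $U=U_L$ for $x<x_1$, and $U=\mathcal R(Y/t)$ for $x>x_1$. On the latter interval $Y$ solves
$$
\partial_xY=\hat\rho(Y/t),\qquad Y=\rho_R(x-u_Rt)\quad\text{for large }x .
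$$
The mass coordinate of the centered rarefaction from $U_I$ to $U_R$ solves the same Lipschitz ODE. Hence $U$ equals that rarefaction for $x>x_1$. Finally, continuity of $Y$ gives $\rho_L(x_1-u_Lt)=\rho_I(x_1-u_It)$, so $x_1/t$ is the speed of the shock.
\end{proof}

\section{Proof of Theorem \ref{thm:trace}}\label{sec:3}

We follow Vasseur's blow-up scheme \cite{V99,V01}. It leads to a solution in a half-plane which conserves all weak entropies and has constant fluxes on the boundary. For $\gamma=3$ this problem is solved by free transport. For $\gamma<3$ we use instead a second family of entropies, which vanish where $\chi$ is positive.

\subsection{A complementary family of entropies}

Fractional derivatives of $\chi$ in $\xi$ play an important part in \cite{LPS}. The one we need is
$$
\Lambda=\frac{(-\partial_\xi^2)^\lambda}{\Gamma(2\lambda+1)},\qquad\text{with norm }\ \|v\|_\Lambda^2=\langle\Lambda v,v\rangle .
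$$
The formulas of Getoor \cite{Ge} and Dyda \cite{Dy} state that
\begin{equation}\label{getoor}
\Lambda(1-\xi^2)_+^\lambda=1,\qquad\Lambda\big[\xi(1-\xi^2)_+^\lambda\big]=(2\lambda+1)\xi\qquad\text{in }(-1,1).
\end{equation}
They are given there for $0<\lambda<1$. Tested against a function in $C_c^\infty(-1,1)$, both sides are analytic in $\{\operatorname{Re}\lambda>0\}$, so \eqref{getoor} holds for all $\lambda>0$. Define distributions in $\xi$ by
$$
E(U)=1-\Lambda\chi(\cdot;U),\qquad F(U)=\xi-\Lambda\sigma(\cdot;U).
$$
Since $\sigma=u\chi+\theta(\xi-u)\chi$ and $\theta(2\lambda+1)=1$, translating and scaling \eqref{getoor} gives
\begin{equation}\label{vanish}
E(U)=F(U)=0\qquad\text{in }(z,w).
\end{equation}
For $\varphi\in C_c^\infty(-1,1)$, $0<\delta\le1$ and a distribution $T$, write
$$
T^\delta(\xi)=\big\langle T,\delta^{-1}\varphi\big((\cdot-\xi)/\delta\big)\big\rangle,\qquad J^\delta=\sigma E^\delta-\chi F^\delta .
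$$
Fix $k=\lceil\lambda\rceil-1$ and $\beta$ with $\max\{\lambda,\frac12\}<\beta<\lambda+\frac12$.

\begin{lemma}\label{lem:kernel}
The following hold uniformly for $U\in K$.
\begin{itemize}
\item[{\rm(i)}] $\chi$ and $\sigma$ are bounded in $C^{k,\lambda-k}(\R)$, and depend continuously on $U$ in $H^\beta(\R)$.
\item[{\rm(ii)}] $|\sigma(\xi)|\le M\chi(\xi)\le C\big(\chi(\xi_0)+|\xi-\xi_0|^\lambda\big)$ for all $\xi,\xi_0$.
\item[{\rm(iii)}] $|E^\delta|+|F^\delta|\le C_\varphi\delta^{-\lambda}$ on $[-M,M]$.
\item[{\rm(iv)}] $|J^\delta|\le C_\varphi$ and $\int|J^\delta|\,d\xi\le C_\varphi\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
The two functions to which $\Lambda$ is applied in \eqref{getoor} belong to $C^{k,\lambda-k}$, and their Fourier transforms are $O((1+|\kappa|)^{-1-\lambda})$. Scaling gives the same bounds for $\chi$ and $\sigma$, uniformly on $K$. Assertion (i) follows by dominated convergence. Assertion (iii) follows from
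$$
\int|\kappa|^{\lambda-1}|\hat\varphi(\delta\kappa)|\,d\kappa=C_\varphi\delta^{-\lambda}.
$$
For (ii), note that $\chi^{1/\lambda}$ is $2M$-Lipschitz in $\xi$. By \eqref{vanish}, $J^\delta(\xi)$ can be nonzero only within distance $\delta$ of $z$ or $w$. There $\chi+|\sigma|\le C\delta^\lambda$, so (iii) gives (iv).
\end{proof}

\subsection{Rigidity in a half-plane}

\begin{proposition}\label{prop:rigid}
Let $\mathbb H$ be $\{x>0\}$ or $\{t>0\}$, and let $U:\mathbb H\to K$ be measurable. Let $\nu$ be a probability measure on $K$, and denote averages over $\nu$ by bars. Suppose that, for every $\xi$, the field equal to $(\chi,\sigma)(\xi;U)$ in $\mathbb H$ and to $(\bar\chi,\bar\sigma)(\xi)$ outside $\mathbb H$ is divergence free in $\R^2$. Then $\nu$ is a Dirac mass.
\end{proposition}

\begin{proof}
Let $\Phi_\xi(t,x)$ be the Lipschitz stream function that vanishes at the origin. Put $\Psi=x-\xi t-\Lambda\Phi$, a distribution in $\xi$ for each $(t,x)$. Then
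$$
\partial_x\Phi_\xi=\chi,\quad\partial_t\Phi_\xi=-\sigma,\qquad\partial_x\Psi^\delta=E^\delta,\quad\partial_t\Psi^\delta=-F^\delta\qquad\text{in }\mathbb H .
$$
On $\partial\mathbb H$ we have $\Phi_\xi=\bar\chi x-\bar\sigma t$ and $\Psi^\delta=\bar E^\delta x-\bar F^\delta t$. For fixed $\xi$, the operator $\mathcal L=\chi\partial_t+\sigma\partial_x$ satisfies
\begin{equation}\label{transport}
\mathcal L\Phi_\xi=0,\qquad\mathcal L\Psi^\delta=J^\delta,\qquad\iint_{\mathbb H}\mathcal Lv\,dx\,dt=0,
\end{equation}
where $v$ is any compactly supported Lipschitz function vanishing on $\partial\mathbb H$. Steps 1--3 treat $\mathbb H=\{x>0\}$.

\medskip
\noindent\emph{Step 1: $\bar F=0$ on the open set $\{\bar\sigma\ne0\}$.} Take $\int\varphi=1$, and suppose $\bar\sigma(\xi_0)\ne0$. Then $\Phi_{\xi_0}$ is not constant on $\mathbb H$, so $\chi(\xi_0;U)>0$ on a set of positive measure. We can therefore choose a compact interval $I$ centered at $\xi_0$, a bounded set $\Omega\subset\mathbb H$ of positive measure, and $b>0$, such that
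$$
|\bar\sigma|\ge b\ \text{ on }I,\qquad\chi(\xi;U(X))\ge b\ \text{ for }\xi\in I,\ X\in\Omega .
$$
For $\xi\in I$, set
$$
R^\delta=\Psi^\delta-\frac{\bar F^\delta(\xi)}{\bar\sigma(\xi)}\,\Phi_\xi .
$$
This function vanishes on $\partial\mathbb H$ and satisfies $\mathcal LR^\delta=J^\delta$.

Suppose $\bar\sigma>0$ on $I$. Apply \eqref{transport} to
$$
v=|R^\delta|\,(L-\Phi_\xi)_+\,\zeta,\qquad\zeta=\big(L-x-(M+1)t\big)_+ .
$$
Since $\Phi_\xi(t,x)\ge-\bar\sigma(\xi)t$, the product of the last two factors has bounded support, uniformly for $\xi\in I$. Also $\mathcal L\zeta\le-\chi$ where $\zeta>0$. Hence
$$
\iint_{\{\zeta>0\}}\chi\,|R^\delta|\,(L-\Phi_\xi)_+\le\iint|J^\delta|\,(L-\Phi_\xi)_+\,\zeta .
$$
If $\bar\sigma<0$, the same estimate holds with $t$ replaced by $-t$ in $\zeta$. Taking $L$ large and using Lemma \ref{lem:kernel}(iv), we obtain
$$
\iint_\Omega\int_I|R^\delta|\,d\xi\,dx\,dt\le C\delta .
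$$
Thus, along $\delta=2^{-n}$, we have $R^\delta(X)\to0$ in $L^1(I)$ for all $X$ in a subset $\Omega'\subset\Omega$ of full measure.

Let $\psi$ be smooth and supported in the interior of $I$. Since $\beta>\frac12$, the space $H^\beta$ is an algebra and $\psi/\bar\sigma\in H^\beta$. Since $\beta>\lambda$, we have $\bar F^\delta\to\bar F$ in $H^{-\beta}_{loc}$. Consequently,
\begin{equation}\label{prop}
\langle\Psi(X),\psi\rangle=\Big\langle\bar F,\frac{\psi\,\Phi(X)}{\bar\sigma}\Big\rangle\qquad\text{for }X\in\Omega'.
\end{equation}
By Fubini's theorem, we can choose $X=(t,x)\in\Omega'$ with the following properties. The formula for $\partial_x\Phi$ holds on the line of time $t$, and $x$ is both a Lebesgue point of $U(t,\cdot)$ and a density point of the slice of $\Omega'$.

Take difference quotients of \eqref{prop} in $x$ within this slice. The left side tends to $\langle E(U(X)),\psi\rangle$, which is zero by \eqref{vanish}. The quotients of $\Phi$ tend to $\chi(\cdot;U(X))$ in $H^\beta$, by Lemma \ref{lem:kernel}(i). Therefore
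$$
\big\langle\bar F,\ \psi\,\chi(\cdot;U(X))/\bar\sigma\big\rangle=0 .
$$
By density this holds for all $\psi\in H^\beta$ supported in the interior of $I$. Choosing $\psi=\psi_0\bar\sigma/\chi(\cdot;U(X))$, with $\psi_0$ a test function, shows that $\bar F=0$ near $\xi_0$.

\medskip
\noindent\emph{Step 2: $|\bar\sigma(\xi)|\le C\dist(\xi,\supp\bar F)^\lambda$.} Since $\bar\sigma\in C^{k,\lambda-k}$, it suffices to show that its Taylor polynomial of degree $k$ vanishes at each $\xi_0\in\supp\bar F$. Suppose it does not. By Step 1, $\bar\sigma(\xi_0)=0$. So $\xi_0$ is an isolated zero, of order at most $k<\lambda$. By Step 1 again, near $\xi_0$ the distribution $\bar F$ is a nonzero finite combination of the Dirac mass at $\xi_0$ and its derivatives. Hence, for a suitable $\varphi$,
\begin{equation}\label{blow}
|\bar F^\delta(\xi_0)|\to\infty\qquad\text{as }\delta\to0 .
\end{equation}

The function $\Phi=\Phi_{\xi_0}$ vanishes on $\{x=0\}$ and satisfies $|\partial_t\Phi|\le M\partial_x\Phi$. We claim that
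$$
b_0:=\inf_t\Phi(t,1)>0 .
$$
Otherwise $\Phi(t_n,1)\to0$ along a sequence. On the rectangles
$$
Q_n=\{|t-t_n|\le1/(2M),\ 0\le x\le1/2\}
$$
we have $0\le\Phi\le\Phi(t_n,1)$, so $\iint_{Q_n}\chi(\xi_0;U)\to0$. Test the divergence-free condition with translates of a fixed bump function. By Lemma \ref{lem:kernel}(ii), for every $\xi$,
$$
|\bar\sigma(\xi)|\le C\iint_{Q_n}\chi(\xi;U)\le C|\xi-\xi_0|^\lambda+o(1).
$$
This contradicts the order of the zero, and proves the claim.

The function $\widetilde\Psi=\Psi^\delta(\xi_0)+\bar F^\delta(\xi_0)t$ vanishes on $\{x=0\}$ and is bounded on $\{0\le x\le1\}$. It satisfies $\mathcal L\widetilde\Psi=J^\delta+\chi\bar F^\delta(\xi_0)$. Apply \eqref{transport} to
$$
v=(b_0-\Phi)_+\,\widetilde\Psi\,(1-|t|/T)_+,
$$
which vanishes for $x\ge1$. For a.e.\ $t$ we have $\int_0^1(b_0-\Phi)_+\chi\,dx=b_0^2/2$. Dividing by $T$ and letting $T\to\infty$ gives
$$
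\tfrac12b_0^2\,|\bar F^\delta(\xi_0)|\le b_0\sup|J^\delta|\le b_0C_\varphi ,
$$
contrary to \eqref{blow}.

\medskip
\noindent\emph{Step 3: conclusion.} Take $\int\varphi=1$ again. By Step 2 and Lemma \ref{lem:kernel}(iii), the functions $\bar\sigma\bar F^\delta$ are uniformly bounded and tend to zero pointwise. They are supported in $[-M,M]$, so $\langle\bar F,\bar\sigma\rangle=0$. In the same way, \eqref{vanish} gives $\langle F(U),\sigma(\cdot;U)\rangle=0$ for every state. These identities read
$$
\|\bar\sigma\|_\Lambda^2=\int\xi\,\bar\sigma\,d\xi,\qquad\|\sigma(\cdot;U)\|_\Lambda^2=\int\xi\,\sigma(\xi;U)\,d\xi .
$$
Their right sides are linear in $\sigma$. Therefore
$$
\int_K\|\sigma(\cdot;U)-\bar\sigma\|_\Lambda^2\,d\nu=\int_K\|\sigma(\cdot;U)\|_\Lambda^2\,d\nu-\|\bar\sigma\|_\Lambda^2=0 .
$$
The map $U\mapsto\sigma(\cdot;U)$ is injective, because the support of $\sigma$ is $[z,w]$ away from the vacuum and is empty at the vacuum. Hence $\nu$ is a Dirac mass.

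\medskip
\noindent\emph{Step 4: the case $\mathbb H=\{t>0\}$.} Replace $(\bar\sigma,\bar F)$ by $(\bar\chi,\bar E)$. In Step 1, use the test function $v=|R^\delta|\,(L-|x|-(M+1)t)_+$. The rest of that step is unchanged and gives $\bar E=0$ on $\{\bar\chi>0\}$. Step 2 now follows by averaging Lemma \ref{lem:kernel}(ii). In Step 3 the identities become $\|\bar\chi\|_\Lambda^2=\int\bar\chi$ and $\|\chi\|_\Lambda^2=\int\chi$, with the same conclusion.
\end{proof}

\subsection{The blow-up argument}

\begin{proof}[Proof of Theorem \ref{thm:trace}]
Let $\mu_g=-\partial_t\eta_g(U)-\partial_xq_g(U)$ and $\mu=\mu_{\xi^2}\ge0$. Since $U$ is bounded, $\mu$ is finite on bounded subsets of $\{t>0\}$. For a polynomial $g$, the functions $C_g\xi^2\pm g$ are convex on $[-M,M]$ if $C_g$ is large. Hence $|\mu_g|\le C_g\mu$.

Put $\widetilde U(t,y)=U(t,h(t)+y)$, and keep the notation $\mu_g$, $\mu$ in these coordinates. Then
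$$
\partial_t\eta_g(\widetilde U)+\partial_y\big[(q_g-h'\eta_g)(\widetilde U)\big]=-\mu_g .
$$
Tested against a smooth function of $t$, the bracket has locally bounded variation in $y$. So it has a weak-$*$ limit $b_g(t)$ as $y\downarrow0$ outside a null set, which we may take to be the same for all polynomials $g$. For $v\in C_c^1((0,\infty)\times\R)$,
\begin{equation}\label{green}
\iint_{y>0}\big[\eta_g\,\partial_tv+(q_g-h'\eta_g)\,\partial_yv\big]\,dy\,dt+\int b_g(t)\,v(t,0)\,dt=\int_{y>0}v\,d\mu_g .
\end{equation}
Take any sequence $y_n\downarrow0$ outside the null set. A subsequence of $\widetilde U(\cdot,y_n)$ generates a Young measure $\nu_t$, and
\begin{equation}\label{young}
b_g(t)=\int_K\big(q_g-h'(t)\eta_g\big)\,d\nu_t\qquad\text{for a.e. }t .
\end{equation}

The restriction of $\mu$ to $\{y>0\}$ does not charge the line $\{y=0\}$. By the standard density theorem for Radon measures,
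$$
\mu\big((t_0-\ep,t_0+\ep)\times(0,\ep)\big)=o(\ep)\qquad\text{for a.e. }t_0 .
$$
Fix such a $t_0>0$ at which \eqref{young} holds, and which is a Lebesgue point of $h'$ and of every $b_g$. Let $s=h'(t_0)$. By Proposition \ref{prop:compact}, along a sequence $\ep\to0$ the maps $U(t_0+\ep t,h(t_0)+\ep x)$ converge in $L^1_{loc}(\R^2)$ to some $U^0$. Then $\widetilde U(t_0+\ep t,\ep y)$ converges to $U^0(t,st+y)$.

In the rescaled form of \eqref{green}, the right side tends to zero and $b_g$ tends to the constant $b_g(t_0)$. Polynomials are dense, and $\chi,\sigma$ are uniformly continuous in $\xi$. So the limiting identity holds with $(\eta_g,q_g)$ replaced by $(\chi,\sigma)(\xi;\cdot)$, for every $\xi$. The Galilean change $(u,\xi)\mapsto(u-s,\xi-s)$ turns $\sigma-s\chi$ into $\sigma$. Proposition \ref{prop:rigid}, with $M+|s|$ in place of $M$, now shows that $\nu_{t_0}$ is a Dirac mass.

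By \eqref{young} and the injectivity of $U\mapsto\sigma-s\chi$, the location $U_+(t_0)$ of this mass does not depend on the sequence $y_n$. This proves \eqref{trace} on the right. On the left, we apply the map $(t,y)\mapsto(-t,-y)$ to the limiting identity and argue in the same way.

Finally, fix any $t_1\ge0$ and repeat the argument on the line $\{t=t_1\}$. The weak traces are now those of $\eta_g(U)$, the blow-up is made at a.e.\ $x$, and Proposition \ref{prop:rigid} is used with $\mathbb H=\{t>0\}$. We find that $U(t,\cdot)$ has an essential limit in $L^1_{loc}$ as $t\downarrow t_1$, and also as $t\uparrow t_1$ if $t_1>0$. By weak-$*$ continuity these limits equal $U(t_1,\cdot)$. Weak lower semicontinuity of the $L^1$ norm extends the convergence to the exceptional times.
\end{proof}

\section{Applications}

\subsection{Large time behavior}

\begin{proof}[Proof of Theorem \ref{thm:large}]
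The maps $U^\ep(t,x)=U(t/\ep,x/\ep)$ are entropy solutions with values in $K$. By assumption, their data converge weak-$*$ to \eqref{riemann}. By \eqref{euler}, they are equicontinuous in time for the weak-$*$ topology. So every limit point given by Proposition \ref{prop:compact} has the datum \eqref{riemann}. Theorem \ref{thm:unique} yields $U^\ep\to\overline U(x/t)$ in $L^1_{loc}$, and $U^\ep(1,\cdot)\rightharpoonup\overline U$.

Let $\eta=\frac12\rho u^2+\Pi(\rho)$, and let $0\le v\in C_c^1(\R)$. For $0<\tau<1$, the energy inequality gives
$$
\int v\,\eta(U^\ep(1,x))\,dx\le\frac1\tau\int_{1-\tau}^1\int v\,\eta(U^\ep)\,dx\,dt+C\tau .
$$
Letting $\ep\to0$ and then $\tau\to0$, we obtain
$$
\limsup_{\ep\to0}\int v\,\eta(U^\ep(1,x))\,dx\le\int v\,\eta(\overline U(x))\,dx .
$$
As $\eta$ is strictly convex on $K$, the convergence of $U^\ep(1,\cdot)$ is strong.
\end{proof}

\subsection{Vanishing viscosity}

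\begin{proof}[Proof of Corollary \ref{cor:visc}]
By \cite{D83,LPS}, every sequence $\ep\to0$ has a subsequence along which $U^\ep$ converges in $L^1_{loc}$ to an entropy solution with the datum \eqref{riemann}. By Theorem \ref{thm:unique}, this limit is always $\overline U(x/t)$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:alg}}\label{sec:A}

The argument follows \cite{D79,LV,KV}. The positive constants $b$ and $C$ may change from line to line, and do not depend on $A$. Put $d=|U_--V|$. The condition $\tilde\eta(U_-)\le0$ gives $d\le CA^{-1/2}$, so $U_-$ stays away from the vacuum when $A$ is large.

\medskip
\noindent\emph{The 1-shock curve.} For $\tau\ge0$, let $S(U_-,\tau)$ be the state with $\rho_+=\rho_-+\tau$ determined by
$$
j^2=\rho_-\rho_+\frac{P(\rho_+)-P(\rho_-)}{\rho_+-\rho_-},\quad j>0,\qquad s=u_--\frac{j}{\rho_-},\qquad u_+=s+\frac{j}{\rho_+}.
$$
These functions are smooth up to $\tau=0$, where $s=u_--c_-$, and $\partial_\tau s<0$. Only a bounded range of $\tau$ is relevant, and $W=S(V,\tau_0)$ for some $\tau_0>0$. Set
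$$
H(U_-,\tau)=B\big(S(U_-,\tau),s(U_-,\tau)\,\big|\,W\big).
$$
Differentiating the Rankine--Hugoniot relation gives Lax's identity
$$
\partial_\tau H(V,\tau)=\partial_\tau s\,\big[\eta(V|S(V,\tau))-\eta(V|W)\big].
$$
Both $\rho_+$ and $u_--u_+$ increase with $\tau$, so $\eta(V|S(V,\tau))$ has a positive derivative for $\tau>0$. Since $H(V,\tau_0)=0$, it follows that $H(V,\tau)\le-2b(\tau-\tau_0)^2$. Moreover, $B(\cdot,s|W)$ vanishes to second order at $W$, so $\nabla H(V,\tau_0)=0$. Hence
\begin{equation}\label{A1}
H(U_-,\tau)\le-2b(\tau-\tau_0)^2+Cd\,\big(|\tau-\tau_0|+d\big)\le-b(\tau-\tau_0)^2+Cd^2 .
\end{equation}
A Taylor expansion of $q(\cdot|V)$ and $\eta(\cdot|V)$ at $V$ gives
\begin{equation}\label{A2}
B(U_-,s|V)\ge(u_--c_--s-Cd)\,\eta(U_-|V).
\end{equation}
If $\tau\ge\tau_0/2$, then $u_--c_--s\ge b$, and \eqref{A1}--\eqref{A2} give $D\le(C-bA)d^2\le0$ for large $A$. If $0\le\tau\le\tau_0/2$, they give
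$$
D\le-b+Cd^2+CAd^3\le-b+CA^{-1/2}<0 .
$$
Thus $D\le0$ along the 1-shock curve whenever $\tilde\eta(U_-)\le0$. In particular,
\begin{equation}\label{A3}
D(U_-,U_-,u_--c_-)\le0 .
\end{equation}

\medskip
\noindent\emph{General triples.} The function $s\mapsto D(U_-,U_-,s)$ is affine, with slope $\tilde\eta(U_-)\le0$. There are three possibilities.
\begin{itemize}
\item If $U_+=U_-$, the hypothesis forces $\tilde\eta(U_-)=0$, and \eqref{A3} applies for every $s$.
\item If $s\ge u_--c_-$, admissibility and \eqref{A3} give $D(U_-,U_+,s)\le D(U_-,U_-,s)\le0$.
\item If $U_+\ne U_-$ and $s<u_--c_-$, the mass flux $j=\rho_-(u_--s)$ exceeds $\rho_-c_-$. Then $\rho_+>0$, and the Rankine--Hugoniot relations give the formula for $j^2$ above. It forces $\rho_+>\rho_-$, so the triple lies on the 1-shock curve.
\end{itemize}
This proves the lemma. \qed

\end{document}
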